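\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\Co}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The Muskat problem with bounded slope]{Singular stationary cones and non-existence for the Muskat problem with bounded slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a bound on the slope, by itself, gives neither regularity nor local existence for the stable Muskat problem. In three dimensions we construct stationary interfaces that are Lipschitz graphs with a conical singularity. Their velocity is bounded and the Rayleigh--Taylor condition holds uniformly, yet they never become $C^1$. In every dimension we also construct an initial interface in $W^{1,\infty}$ that admits no Lipschitz solution on any time interval.
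\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Muskat problem describes two incompressible fluids that move through a porous medium under gravity without mixing. With equal viscosities and normalized constants, the density $\rho$, velocity $v$ and pressure $P$ are functions of time and of $X=(x,z)\in\R^d\times\R$, and satisfy
\begin{equation}\label{darcy}
\partial_t\rho+\dv(\rho v)=0,\qquad \dv v=0,\qquad v+\nabla P+\rho e_z=0.
\end{equation}
In the stable regime the heavy fluid lies below a graph, and we may take $\rho=\sgn(f(t,x)-z)$. After a rescaling of time, \eqref{darcy} becomes the contour equation of C\'ordoba and Gancedo \cite{CG},
\begin{equation}\label{muskat}
\partial_tf=\M(f):=\mathrm{P.V.}\int_{\R^d}\frac{\alpha\cdot\nabla f(x)-\delta_\alpha f(x)}{\la\Delta_\alpha f(x)\ra^{d+1}}\frac{d\alpha}{|\alpha|^{d+1}}.
\end{equation}
Here $\delta_\alpha f(x)=f(x)-f(x-\alpha)$, $\Delta_\alpha f=\delta_\alpha f/|\alpha|$ and $\la s\ra=(1+|s|^2)^{1/2}$, and the principal value is taken at $0$ and at infinity. The scaling $f\mapsto r^{-1}f(rt,rx)$ preserves both the equation and the slope, so the Lipschitz class is critical.

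Local well-posedness is known in subcritical Sobolev spaces \cite{CG,Ma,NP}. For $d=1$ it is also known for large data in the critical spaces $H^{3/2}$ \cite{AN}, $C^1$ \cite{CNX} and $B^{1+1/p}_{p,1}$ \cite{Bes}. Small data in critical Sobolev spaces give global solutions even when the slope is large \cite{CL,GL}. None of these spaces contains a corner or a cone. On the negative side, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} found smooth graphs whose slope becomes infinite at a positive time.

For merely Lipschitz data and $d=1$, global weak solutions exist when the slope is below one \cite{CCGS} or the datum is monotone \cite{DLL}. Cameron \cite{Ca2,Ca3} used the modulus of continuity method of \cite{KNV} to prove the smoothing estimate $|\nabla^2f|\le C/t$ when $\sup f_0'\cdot\sup(-f_0')<1$ for $d=1$, and when $\|\nabla f_0\|_{L^\infty}<5^{-1/2}$ for $d=2$. Small corners and small circular cones are rounded off at once \cite{GGNP,GGHP,Na}. Xu, Cameron, Chen, Hu and Nguyen \cite{XCCHN} obtained local existence and the same smoothing estimate for slopes of any size, under a restriction on the oscillation of $\nabla f_0$ at small scales.

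It is natural to ask whether any such restriction is needed. Constantin, Gancedo, Shvydkoy and Vicol \cite[Section 1.3]{CGSV}, working with $d=1$, proved that a solution stays smooth while its slope is bounded and uniformly continuous. They conjectured that the optimal well-posedness theory should require only a bound on the slope. This raises two questions in each dimension: is a Lipschitz solution smooth at positive times, and does a Lipschitz datum have a Lipschitz solution for a short time? We answer the first negatively for $d\ge2$, and the second negatively for all $d\ge1$.

Our main example is a stationary cone in $\R^3$ with many radial folds. Heuristically, it works as follows. Suppose that thin vertical sheets of heavy and light fluid alternate around the $z$-axis and fill the region $|z|<|x|\sinh\xi_*$. Gravity makes the edge of each sheet retract at unit speed. However, the averaged density, which equals $-1$, $0$ and $1$ from top to bottom, drives a flow that enters horizontally, leaves vertically, and stretches the sheets. The two effects cancel when $\xi_*$ is the positive root $\xi_0\approx1.2$ of
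\[
\xi_0\tanh\xi_0=1.
\]
With $z=|x|\sinh\xi$, the averaged pressure is then a multiple of $|X|(1-\xi\tanh\xi)_+$. This is the conical solution of the Bernoulli problem found by Alt and Caffarelli \cite{AC}.

To make this exact, we model each fold on the curve $\sinh y=\sinh H\cos x$, whose two ends approach Saffman--Taylor fingers \cite{ST}. This curve is a circle in the variable $e^{i(x+iy)}$, which allows us to invert the linearized operator explicitly. The sides of a fold are exponentially close to vertical, so the equation is almost degenerate there, and it is delicate to show that the solution is a graph. As in \cite{CCFGL}, we deal with nearly vertical tangents by complexifying the parameter of the curve. We make all estimates near the boundary of a complex neighborhood of the curve, where the equation does not degenerate, and carry them inside by the maximum principle.

\begin{theorem}\label{thm1}
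Let $d=2$. For every sufficiently large integer $m$ there is a real-analytic function $g_m$ with
\[
g_m(-\theta)=g_m(\theta)=-g_m(\theta+\pi/m),\qquad \lim_{m\to\infty}g_m(0)=\sinh\xi_0,
\]
such that the Lipschitz function $f_m(r\cos\theta,r\sin\theta)=r\,g_m(\theta)$ is stationary in the following two senses.
\begin{enumerate}
\item[(i)] $\M(f_m)(x)=0$ for every $x\ne0$.
\item[(ii)] $\rho=\sgn(f_m(x)-z)$ is a time-independent distributional solution of \eqref{darcy} in all of $\R^3$, with a bounded velocity and a Lipschitz pressure. The velocity on each side is tangent to the interface.
\end{enumerate}
The function $f_m$ is not differentiable at the origin.
\end{theorem}

\begin{remark}
Adding variables on which nothing depends gives singular stationary solutions of \eqref{darcy} for every $d\ge2$. The same interfaces and pressures are stationary for any two positive viscosities: since $v$ is tangent to the interface, one may divide it by the viscosity in each phase. The Rayleigh--Taylor coefficient, that is, the jump of the normal derivative of $P$, equals $2/\la\nabla f_m\ra$ and is bounded below by a positive constant.
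\end{remark}

A \emph{Lipschitz solution} on $[0,T]$ is a function $f\in C([0,T]\times\R^d)\cap L^\infty(0,T;W^{1,\infty}(\R^d))$ that satisfies \eqref{muskat} in distributions, with $\M(f)$ given by the divergence form \eqref{divform} below. This class contains the solutions of \cite{XCCHN}.

\begin{theorem}\label{thm2}
Let $d\ge1$. There is a function $f_0=f_0(x_1)\in W^{1,\infty}(\R^d)$, smooth for $x_1\neq0$ and zero for $x_1\notin[0,1]$, such that for no $T>0$ does \eqref{muskat} have a Lipschitz solution on $[0,T]$ with $f(0)=f_0$.
\end{theorem}

\begin{remark}
The cones grow linearly, as do the self-similar solutions of \cite{GGNP,Na}. They rule out any interior $C^1$ regularity theorem for weak solutions of \eqref{darcy} with a Lipschitz graph as interface. They also show that uniqueness and smoothing cannot both hold for all data of bounded slope. We do not decide whether a solution that is initially \emph{smooth} can become singular while its slope stays bounded, nor whether Lipschitz solutions are smooth when $d=1$.
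\end{remark}

\begin{remark}
Acute planar corners are known to persist for some time in one-phase problems \cite{KLV,APW}, where the Rayleigh--Taylor coefficient vanishes at the corner; see also \cite{BV} for a two-phase Hele-Shaw problem with different viscosities. For the Bernoulli problem, cones with a large discrete symmetry group were recently constructed in \cite{HKM}. We do not use these results. Theorem \ref{thm2} does use the turning solution of \cite{CCFGL}.
\end{remark}

\section{Proof of Theorem \ref{thm1}}

There is no time variable in this section. We use $t$ for a complex parameter, and $(x,y)$ for coordinates on the cylinder $(\R/2\pi\mathbb Z)\times\R$. Let $m$ be large, let $\eps=1/m$, and let $H$ satisfy
\begin{equation}\label{H}
|\eps H-\xi_0|\le\sqrt\eps.
\end{equation}
Set
\[
\lambda=e^{-H},\qquad S=S(y)=\sech\eps y,\qquad T=T(y)=\tanh\eps y,\qquad \Upsilon(\xi)=(\xi\tanh\xi)'.
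\]
A tilde denotes evaluation at a second point, over which we usually integrate. Implicit constants do not depend on $m$ or $H$. Every fixed positive power of $\lambda$ is $O(\eps)$.

We write points of $\R^3$ in the rescaled Mercator coordinates $X=|X|(S\cos\eps x,S\sin\eps x,T)$. On functions that are homogeneous of degree one and have $m$-fold rotational symmetry, the Laplacian becomes a multiple of $\Delta_{x,y}+2\eps^2S^2$. By Lemma \ref{kernel}, this operator has the fundamental solution
\begin{equation}\label{green}
G=\frac1{4\pi}\log\big(2\cosh(y-\tilde y)-2\cos(x-\tilde x)\big)+S\tilde S\,E(x-\tilde x,y-\tilde y),
\end{equation}
where $E$ is the $C^1$ function
\[
E(x,y)=\frac1{4\pi}\sum_{j\bmod m}\Lambda_j(1-\log2\Lambda_j),\qquad \Lambda_j=\cosh\eps y-\cos\eps(x+2\pi j).
\]
Given a closed curve $\Gamma$ going once around the cylinder, define
\[
d\mu=\frac{S(y)^2}{S(H)^2}\,dx\ \text{ on }\Gamma,\qquad M=\int d\mu,\qquad Q=2\int G\,d\tilde\mu=Q_0+Q_1,
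\]
where $Q_0$ and $Q_1$ correspond to the two terms of \eqref{green}. The following reduction is proved in the Appendix.

\begin{lemma}\label{reduction}
Let $\Gamma$ be the graph of a real-analytic function $Y$ with $Y(-x)=Y(x)=-Y(\pi-x)$. Suppose that the mean of the two one-sided gradients of $Q$ is tangent to $\Gamma$ everywhere. Then $f=r\sinh(\eps Y(m\theta))$ satisfies {\rm(i)} and {\rm(ii)} of Theorem \ref{thm1}.
\end{lemma}

\medskip\noindent\textbf{The curves.}
For a small absolute constant $a>0$, fixed in the proof of Lemma \ref{lembc}, let
\[
\U=\U_a=\{|\arg t|<a\}\cup\{|\arg(-t)|<a\}\cup\{|t|<a\lambda\}\cup\{|t|>(a\lambda)^{-1}\}.
\]
This is an annular neighborhood of $\hat\R=\R\cup\{\infty\}$ in the Riemann sphere. Most estimates will be made on the half collar
\[
\Co=\{t\in\U_a\setminus\U_{a/2}:|t|\le1\}.
\]
Put $D=t\,d/dt$ and
\[
h(t)=\max\{-H,\min\{H,-\log|t|\}\},\qquad \ell=H-|h|,\qquad w=e^{-3\ell/4}.
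\]
Roughly, $h$ is the height of a point of the curve, and $\ell$ is its distance to the nearer tip. Let $\X$ be the complex Banach space of holomorphic functions on $\U$ with
\[
\eta(-t)=\eta(1/t)=-\eta(t),\qquad \|\eta\|=\sup_\U\,(|\eta|+|D\eta|)/w<\infty.
\]
We call $\eta$ \emph{real} if it is real on $\R$. For $\|\eta\|\le\sqrt\eps$, put $\tau=te^{i\eta}$ and $\tau^*=te^{-i\eta}$, and define $x(t)$ and $y(t)$ by
\begin{equation}\label{curve}
e^{i(x+iy)}=\frac{\lambda+i\tau}{1-i\lambda\tau},\qquad e^{-i(x-iy)}=\frac{\lambda-i\tau^*}{1+i\lambda\tau^*},\qquad (x,y)(0)=(0,H).
\end{equation}
These functions are holomorphic on $\U$, with $x$ defined modulo $2\pi$. The maps $t\mapsto-t$ and $t\mapsto1/t$ send $(x,y)$ to $(-x,y)$ and $(\pi-x,-y)$ respectively. We take $\Gamma$ to be the image of $\hat\R$. It is a real curve when $\eta$ is real. Complex $\eta$ are allowed only so that Cauchy's inequality will give a Lipschitz bound.

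We have $x=x_++x_-$, where $x_+=\frac1{2i}\log\frac{\lambda+i\tau}{\lambda-i\tau^*}$ and $x_-=\frac1{2i}\log\frac{1+i\lambda\tau^*}{1-i\lambda\tau}$. Thus
\[
Dx_+=D\eta+\frac\lambda{2i}\Big(\frac{1-iD\eta}{\lambda-i\tau^*}-\frac{1+iD\eta}{\lambda+i\tau}\Big),\qquad
Dx_-=\frac\lambda2\Big(\frac{\tau^*(1-iD\eta)}{1+i\lambda\tau^*}+\frac{\tau(1+iD\eta)}{1-i\lambda\tau}\Big).
\]
A superscript $0$ refers to $\eta=0$. In that case $\sinh y^0=\sinh H\cos x^0$, and
\begin{equation}\label{ref}
\begin{gathered}
y^0=\frac12\log\frac{1+\lambda^2t^2}{\lambda^2+t^2},\qquad Dx^0_+=\frac{\lambda t}{\lambda^2+t^2},\qquad Dx^0_-=\frac{\lambda t}{1+\lambda^2t^2},\\
Dx^0=\frac{\lambda(1+\lambda^2)\,t(1+t^2)}{(\lambda^2+t^2)(1+\lambda^2t^2)},\qquad
\frac{Dx^0_+-Dx^0_-}{Dx^0}=\tanh y^0=\frac{1-\lambda^2}{1+\lambda^2}\cdot\frac{1-t^2}{1+t^2}.
\end{gathered}
\end{equation}
On $\U$ we have $|\lambda+i\tau|\simeq\lambda+|t|$ and $|1-i\lambda\tau|\simeq1+\lambda|t|$, and likewise for the factors containing $\tau^*$. The formulas above therefore give, on $\U$,
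\begin{equation}\label{basicU}
\begin{gathered}
|x-x^0|+|y-y^0|+|Dx-Dx^0|\lesssim\sqrt\eps\,w,\qquad |Dx^0|\lesssim e^{-\ell},\\
y=h+O(1),\qquad |Dy|\lesssim1,\qquad |\cos x|\lesssim w,
\end{gathered}
\end{equation}
and, on $\Co$,
\begin{equation}\label{basicC}
\begin{gathered}
|Dx^0|\simeq\lambda/|t|\simeq e^{-\ell},\qquad |\tanh y^0|\simeq1,\qquad |Dx^0_-|\lesssim\lambda\le\min\{e^{-\ell},\lambda^{1/4}w\},\\
Dx_+=Dx^0_++D\eta+O(\sqrt\eps\,e^{-\ell}),\qquad Dx_-=Dx^0_-+O(\sqrt\eps\,\lambda).
\end{gathered}
\end{equation}
In particular $|y^0|\simeq\la h\ra$ on $\Co$. Since $\Upsilon(\xi)/\xi>0$ on $\R$, the only zeros of $\Upsilon(\eps y^0)$ in $\U$ are simple ones at $\pm1$. Since $|h|+\ell=H\simeq m$,
\begin{equation}\label{lower}
|\Upsilon(\eps y^0)|\simeq\eps\la h\ra\gtrsim\la\ell\ra^{-1}\quad\text{on }\Co.
\end{equation}

\medskip\noindent\textbf{The equation.}
Let $\eta$ be real, and put $\Pi(\tau)=|\lambda+i\tau||1-i\lambda\tau|$. By \eqref{curve},
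\begin{equation}\label{dist}
2\cosh(y-\tilde y)-2\cos(x-\tilde x)=\frac{(1+\lambda^2)^2|\tau-\tilde\tau|^2}{\Pi(\tau)\Pi(\tilde\tau)}.
\end{equation}
In the conformal coordinate $\tau$, therefore, $Q_0=\frac1\pi\int\log|\tau-\tilde\tau|\,d\tilde\mu-\frac M{2\pi}\log\Pi(\tau)$ up to a constant. On the curve, $\arg(\tau-\tilde\tau)$ agrees modulo $\pi$ with
\[
\vartheta(t,\tilde t)=\frac{\eta+\tilde\eta}2+\arctan(q\tan\gamma),\qquad q=\frac{t+\tilde t}{t-\tilde t},\qquad\gamma=\frac{\eta-\tilde\eta}2.
\]
By the Cauchy--Riemann equations and the jump relations for a single layer potential, the mean of the two boundary values of $\partial_yQ_0\,Dx-\partial_xQ_0\,Dy$ is
\begin{equation}\label{defN}
N=-\frac1\pi\int D\vartheta\,d\tilde\mu+\frac M{2\pi}(Dx_+-Dx_-).
\end{equation}
On $\Gamma$ we have $\nabla Q_1=(b,-c)$, where
\begin{equation}\label{defbc}
b=2\int\partial_x(S\tilde SE)\,d\tilde\mu,\qquad c=-2\int\partial_y(S\tilde SE)\,d\tilde\mu.
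\end{equation}
The tangency condition of Lemma \ref{reduction} is thus
\begin{equation}\label{main}
c\,Dx=N-b\,Dy.
\end{equation}
For complex $\eta$ we take \eqref{defN} and \eqref{defbc} as definitions, with $E$ continued as in Lemma \ref{kernel}. By the symmetries of the curve, $N$ and $b$ are odd in $t$, $c$ is even, and all three change sign under $t\mapsto1/t$.

There are three main lemmas. In the first two we assume \eqref{H} and $\|\eta\|\le\sqrt\eps$.

\begin{lemma}\label{lembc}
The functions $b$ and $c$ extend holomorphically to $\U$, and
\[
c=T(H)\Upsilon(\eps y^0)(1+O(\eps))\quad\text{on }\U,\qquad |b|\lesssim\eps e^{-\ell}\quad\text{on }\Co.
\]
\end{lemma}

\begin{lemma}\label{lemN}
The function $N$ is holomorphic on $\U$. On $\Co$ it satisfies
\begin{align}
N&=Dx^0_+-Dx^0_-+O(\sqrt\eps\,e^{-\ell}),\label{N1}\\
Dx-N&=D\mathcal T\eta+O(\eps w),\qquad\text{where}\quad \mathcal T\eta(t)=\frac1\pi\int_\R\frac{t\eta-\tilde t\tilde\eta}{t-\tilde t}\,d\tilde x^0_+.\label{N2}
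\end{align}
\end{lemma}

\begin{lemma}\label{lemS}
There is a linear map $\mathcal S:\X\to\X$ of norm $O(1)$, preserving real functions, such that $D\mathcal T\mathcal S\psi=D\psi+O(\lambda\|\psi\|)$ on $\Co$.
\end{lemma}

The proofs give explicit integral formulas for $b$, $c$, $N$ and $\mathcal S\psi$ on $\U$. These formulas depend holomorphically on $\eta$ or $\psi$. They are also continuous under convergence of $H$ together with locally uniform convergence of $\eta$ or $\psi$.

\begin{proof}[Proof of Theorem \ref{thm1}]
\textbf{Step 1: expansion of the equation.}
By Lemma \ref{lembc}, the only zeros of $c$ are simple ones at $\pm1$, where $N-b\,Dy$ vanishes by symmetry. Hence
\[
\mathcal F(\eta)=Dx-\frac{N-b\,Dy}c=(Dx-N)+\Big(1-\frac1c\Big)N+\frac{b\,Dy}c
\]
is holomorphic on $\U$, odd, and invariant under $t\mapsto1/t$. Put
\[
c_H=T(H)\Upsilon(\eps H)=1+S(H)^2(\eps H\tanh\eps H-1),\qquad \sigma=1-\frac1{c_H}.
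\]
Then $\sigma$ has the sign of $\eps H-\xi_0$ and is comparable to it in size.

On $\Co$ we have $c=c_H+O(\eps\la\ell\ra)$, and $|c|^{-1}\lesssim\la\ell\ra$ by \eqref{lower}. So $1-1/c=\sigma+O(\eps\la\ell\ra^2)$. Also $N=Dx^0+O(\sqrt\eps\,e^{-\ell}+\lambda)$ by \eqref{N1}. Since $\la\ell\ra^2e^{-\ell}\lesssim w$, it follows that
\[
\mathcal F(\eta)=D\mathcal T\eta+\sigma Dx^0+O(\eps w)\quad\text{on }\Co.
\]
Fix $c_1>0$ so that $\|\psi\|\le c_1\sqrt\eps$ implies $\|\mathcal S\psi\|\le\sqrt\eps$. For such $\psi$, Lemma \ref{lemS} gives
\begin{equation}\label{expansion}
\mathcal F(\mathcal S\psi)=D\psi+\sigma Dx^0+\mathcal E(\psi),\qquad |\mathcal E(\psi)|\lesssim\eps w,
\end{equation}
at first on $\Co$, and by symmetry on $\U_a\setminus\U_{a/2}$. The only zeros of $Dx^0$ in $\U$ are simple ones at $0$ and $\infty$, where the odd function $\mathcal E$ vanishes. So the maximum principle applies to $\mathcal E^4/(Dx^0)^3$, and shows that \eqref{expansion} holds on all of $\U$.

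\smallskip\noindent
\textbf{Step 2: solution for fixed $H$.}
Let $F$ be holomorphic on $\U$, odd and invariant under inversion, with $|F|\le w$. Put
\[
[F]=\frac1\pi\int_0^\infty F\,\frac{dt}t,\qquad \mathcal IF(t)=\int_1^t\big(F-[F]Dx^0\big)(s)\,\frac{ds}s.
\]
Schwarz's lemma in the discs about $0$ and $\infty$ gives $[F]=O(1)$. The integrals of $(F-[F]Dx^0)\,ds/s$ over the four arcs of $\hat\R$ between $0,1,\infty,-1$ are equal by symmetry, and they vanish because $[Dx^0]=1$. Thus $\mathcal IF$ is single-valued and has the symmetries of $\X$. Integrate from $\pm1$ to $\pm|t|$ along the real axis, and then along a circular arc. Since $w$ grows exponentially in $|\log|s||$ until the discs are reached, this gives $\|\mathcal IF\|\lesssim1$.

The map $\psi\mapsto-\mathcal I\mathcal E(\psi)$ is therefore $O(\eps)$ on the ball of radius $c_1\sqrt\eps$ in $\X$. By Cauchy's inequality on complex lines, its Lipschitz constant on the ball of half that radius is $O(\sqrt\eps)$. For large $m$ it has a unique fixed point $\psi_H$ in the smaller ball, and $\|\psi_H\|\lesssim\eps$. Iteration from $0$ shows that $\psi_H$ is real. By \eqref{expansion},
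\[
\mathcal F(\mathcal S\psi_H)=\big(\sigma+[\mathcal E(\psi_H)]\big)Dx^0.
\]

\smallskip\noindent
\textbf{Step 3: choice of $H$.}
Suppose that $H_n\to H$. By Montel's theorem, every subsequence of $\psi_{H_n}$ has a further subsequence that converges locally uniformly in the domain $\U$ belonging to $H$. The limit has norm $O(\eps)$ and solves the fixed point equation, so it equals $\psi_H$. Hence $\sigma+[\mathcal E(\psi_H)]$ is a real continuous function of $H$.

This function equals $\sigma+O(\eps)$. At the two ends of the interval \eqref{H}, $\sigma$ has opposite signs and size comparable to $\sqrt\eps$. So the function has a zero. For this $H$ and $\eta=\mathcal S\psi_H$, equation \eqref{main} holds.

\smallskip\noindent
\textbf{Step 4: the curve is a graph.}
By \eqref{ref}, the zeros of $Dx^0_+-Dx^0_-$ in $\U$ are simple ones at $0,\infty,\pm1$. The function $N-b\,Dy$ vanishes at these points. Thus
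\[
\frac{N-b\,Dy}{Dx^0_+-Dx^0_-}
\]
is holomorphic on $\U$ and invariant under inversion. By \eqref{basicC}, \eqref{N1} and Lemma \ref{lembc}, it equals $1+O(\sqrt\eps)$ on $\Co$, and therefore on $\U$. Now \eqref{main} and Lemma \ref{lembc} give
\[
\frac{dx}{dx^0}=\frac{\tanh y^0}{T(H)\Upsilon(\eps y^0)}\,(1+O(\sqrt\eps))>0\quad\text{on }\hat\R,
\]
including the points where $y^0=0$. Since $x^0:\hat\R\to\R/2\pi\mathbb Z$ is an analytic diffeomorphism, so is $x$. Hence $\Gamma$ is the graph of an analytic function $Y$ with $Y(0)=H$.

Lemma \ref{reduction} gives (i) and (ii) with $g_m(\theta)=\sinh(\eps Y(m\theta))$, and \eqref{H} gives the limit of $g_m(0)$. If $f_m$ were differentiable at $0$, it would be linear by homogeneity, and then zero by its rotational symmetry. This is impossible because $g_m(0)>0$.
\end{proof}

\subsection{The main estimates}
We now prove Lemmas \ref{lembc}--\ref{lemS}. Let
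\[
d\nu=\frac{dt}{(\lambda+|t|)(1+\lambda|t|)}\quad\text{on }\R,\qquad k=k(t,\tilde t)=e^{-|h-\tilde h|}.
\]
Each set $\{j\le h\le j+1\}$ has $\nu$-measure $O(1)$. Also $|\ell-\tilde\ell|\le|h-\tilde h|$, so $k\tilde w\le k^{1/4}w$ and $k\tilde w^2\le e^{-\ell}e^{-\tilde\ell/2}$. Summing geometric series gives
\begin{equation}\label{sums}
\int\la h-\tilde h\ra k\tilde w\,d\tilde\nu\lesssim w,\qquad
\int k(w+\tilde w)\tilde w\,d\tilde\nu\lesssim e^{-\ell},\qquad
\int_{|t|\le|\tilde t|\le1}\la h-\tilde h\ra^3\tilde w\,d\tilde\nu\lesssim w.
\end{equation}
We have $S^2/S(H)^2=1+O(\eps\la\ell\ra)$ and $\int dx=2\pi$. Together with \eqref{basicU} and Schwarz's lemma in the two discs, this yields
\begin{equation}\label{mass}
|d\mu|\lesssim w\,d\nu,\qquad M=2\pi+O(\eps),\qquad\int|d\mu-dx^0|\lesssim\sqrt\eps.
\end{equation}
The bound on $d\mu/dt$ holds at complex points of $\U$ as well.

\begin{proof}[Proof of Lemma \ref{lembc}]
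Let $\chi(t)=\sgn(1-|t|)$ and
\begin{equation}\label{E0}
E_0(y)=\frac m{4\pi}(\sinh\eps y-\eps y\cosh\eps y).
\end{equation}
In \eqref{defbc} write $E=E^\sharp-\tilde\chi E_0(y-\tilde y)$. The second term does not contribute to $b$. To find its contribution to $c$, note that
\[
S\tilde SE_0(y-\tilde y)=\frac m{4\pi}\big(T-\tilde T-\eps(y-\tilde y)(1-T\tilde T)\big).
\]
By the symmetry $\tilde t\mapsto1/\tilde t$, only the part that is odd in $\tilde y$ survives integration against $\tilde\chi\,d\tilde\mu$. The $y$-derivative of that part is $\Upsilon(\eps y)\tilde T/4\pi$. Since $\chi T=T(H)+O(\eps\la\ell\ra)$, we obtain
\begin{equation}\label{cmain}
c=A\,\Upsilon(\eps y)+c^\sharp,\qquad A=\frac1{2\pi}\int\chi T\,d\mu=T(H)+O(\eps),
\end{equation}
where $c^\sharp$ is defined by \eqref{defbc} with $E^\sharp$ in place of $E$. We shall continue $b$ and $c^\sharp$ and prove that
\begin{equation}\label{goal}
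|b|\lesssim\eps e^{-\ell},\qquad |c^\sharp|\lesssim\eps^2w\qquad\text{on }\Co.
\end{equation}

Fix $t_0\in[-2,2]$, and put $r_0=\lambda+|t_0|$ and $I=(t_1,t_2)=(t_0-r_0/10,\,t_0+r_0/10)$. We continue $b$ and $c^\sharp$ to the set $\{t\in\U:|t-t_0|<3ar_0\}$. These sets cover $\U\cap\{|t|\le2\}$. Each of their points is joined to $\R$ by a vertical segment within the set, so the continuations agree on overlaps. The rest of $\U$ is then covered by inversion.

\smallskip\noindent
\textbf{Case 1: $\tilde t\notin I$.}
Here $|t_0-\tilde t|\gtrsim r_0+|\tilde t|$. By \eqref{dist} with $\eta=0$, the points $(x^0,y^0)(t_0)$ and $(x^0,y^0)(\tilde t)$ are at distance at least $2\delta$ on the cylinder, for a small absolute constant $\delta$. The points $(x,y)(t)$ and $(x,y)(\tilde t)$ differ from them by $O(a+\sqrt\eps)$, with an absolute constant. We fix $a$ so small that Lemma \ref{kernel}(iii) applies to $(x-\tilde x,y-\tilde y)$. The integrands are then holomorphic in $t$.

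Let $t\in\Co$. By \eqref{basicU} we have $|\sin(x-\tilde x)|\lesssim w+\tilde w$, so
\[
|\partial_xE|\lesssim\eps^2\la h-\tilde h\ra k(w+\tilde w)\lesssim\eps k(w+\tilde w).
\]
In the notation of Lemma \ref{kernel}, there are three possibilities.
\begin{itemize}
\item If $|\tilde t|>1$, then $E^\sharp=E^+$ and $h\ge\tilde h$.
\item If $|\tilde t|<|t|$, then $E^\sharp=E^-$ and $h\le\tilde h$.
\item If $|t|\le|\tilde t|<1$, then $E^\sharp=E^++2E_0$ and $h\ge\tilde h$.
\end{itemize}
Since $|E_0|+|E_0'|\lesssim\eps^2\la y\ra^3$ for $|y|\lesssim m$, we get
\[
|E^\sharp|+|\partial_yE^\sharp|\lesssim\eps^2\la h-\tilde h\ra k+\eps^2\la h-\tilde h\ra^3\mathbf 1_{|t|\le|\tilde t|\le1}.
\]
By \eqref{sums} and \eqref{mass}, this part of each integral satisfies \eqref{goal}.

\smallskip\noindent
\textbf{Case 2: $\tilde t\in I$.}
Let $\mathcal V=\U\cap\{|t-t_0|<r_0/10\}$. Any two points of $\mathcal V$ can be joined in $\U$ by a path of length comparable to their distance, and $\tau'=1+O(\sqrt\eps)$. So the difference quotients of $\tau$ on $\mathcal V\times\mathcal V$ are $1+O(\sqrt\eps)$. On the disc $|\tau-t_0|<r_0/9$, the derivative
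\[
\frac{d(x+iy)}{d\tau}=\frac{1+\lambda^2}{(\lambda+i\tau)(1-i\lambda\tau)}
\]
equals $(\lambda+it_0)^{-1}$ up to a relative error less than $1/4$. The corresponding statements hold for $\tau^*$ and $x-iy$. Hence, on $\mathcal V\times\mathcal V$, we have $|x-\tilde x|,|y-\tilde y|\le1/2$ and
\[
(x-\tilde x)^2+(y-\tilde y)^2=r_0^{-2}(t-\tilde t)^2e^{u(t,\tilde t)},
\]
with $u$ holomorphic and $O(1)$.

By Lemma \ref{kernel}(ii), the contribution of $I$ to $b$ or to $c^\sharp$ at a real point $t$ therefore has the form
\[
\int_I\Big(K_1(t,\tilde t)\log\frac{|t-\tilde t|}{r_0}+K_2(t,\tilde t)\Big)\frac{d\tilde t}{r_0},
\]
with $K_1$ and $K_2$ holomorphic on $\mathcal V\times\mathcal V$. For $c^\sharp$ they are $O(\eps^2w(t_0))$. For $b$ they are $O(\eps^2w(t_0)^2)$, because of the additional factor $|x-\tilde x|\lesssim|\sin(x-\tilde x)|\lesssim w(t_0)$. The logarithmic term continues to complex $t$ as
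\[
\int_{t_1}^tK_1\log\frac{t-\tilde t}{r_0}\,\frac{d\tilde t}{r_0}+\int_t^{t_2}K_1\log\frac{\tilde t-t}{r_0}\,\frac{d\tilde t}{r_0},
\]
with principal logarithms, the paths being the broken lines through $\re t$. The logarithms are integrable along these paths, and $w^2\le e^{-\ell}$. So this part also satisfies \eqref{goal}.

\smallskip
Finally, $\Upsilon(\eps y)=\Upsilon(\eps y^0)+O(\eps^{3/2}w)$. By \eqref{lower}, \eqref{cmain} and \eqref{goal},
\[
\frac c{\Upsilon(\eps y^0)}=A+O(\eps^{3/2}\la\ell\ra w)=T(H)+O(\eps)\quad\text{on }\Co.
\]
This quotient is invariant under inversion, and it is holomorphic on $\U$ because $c(\pm1)=0$. The maximum principle extends the estimate to $\U$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemN}]
Let $t\in\U$ and $\tilde t\in\R$. Integrating $D\eta$ along a circular arc and a real segment gives $|\gamma|\lesssim\|\eta\|\min\{1,|t-\tilde t|/|t|\}$. Hence $q\tan\gamma$ is holomorphic in $t$ and $O(\sqrt\eps)$. It follows that $\vartheta$ and $N$ are holomorphic on $\U$.

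Using $Dq=(1-q^2)/2$, we compute
\[
D\vartheta=\frac{D\eta}2+\frac{q\,D\eta+(1-q^2)\sin\gamma\cos\gamma}{2\big(1-(1-q^2)\sin^2\gamma\big)}.
\]
The part that is linear in $\eta$ is
\begin{equation}\label{L}
L[\eta]=D\,\frac{t\eta-\tilde t\tilde\eta}{t-\tilde t}=\frac t{t-\tilde t}D\eta-\frac{t\tilde t}{(t-\tilde t)^2}(\eta-\tilde\eta).
\end{equation}
Now let $t\in\Co$. Then $|t-\tilde t|\simeq|t|+|\tilde t|$, so that $|1-q^2|+\big|\frac t{t-\tilde t}-\mathbf 1_{|\tilde t|<|t|}\big|\lesssim k$. Consequently
\begin{equation}\label{theta}
|D\vartheta-L[\eta]|\lesssim\eps k(w+\tilde w),\qquad
\big|L[\eta]-\mathbf 1_{|\tilde t|<|t|}D\eta\big|\lesssim\sqrt\eps\,k(w+\tilde w).
\end{equation}

By symmetry, the set $\{|\tilde t|<1\}$ has $\mu$-measure $M/2$. Hence
\[
N=\frac M{2\pi}(Dx_+-D\eta-Dx_-)-\frac1\pi\int\big(D\vartheta-\mathbf 1_{|\tilde t|<1}D\eta\big)\,d\tilde\mu.
\]
By \eqref{basicC} and \eqref{mass}, the first term is $Dx^0_+-Dx^0_-+O(\sqrt\eps\,e^{-\ell})$. By \eqref{theta}, the integrand in the second is at most $C\sqrt\eps\,\big(k(w+\tilde w)+w\mathbf 1_{|t|\le|\tilde t|<1}\big)$. By \eqref{sums}, its integral is $O(\sqrt\eps\,(e^{-\ell}+w^2))=O(\sqrt\eps\,e^{-\ell})$. This proves \eqref{N1}.

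For \eqref{N2}, write
\[
Dx-N=\frac1\pi\int D\vartheta\,d\tilde\mu+\Big(1-\frac M{2\pi}\Big)Dx_++\Big(1+\frac M{2\pi}\Big)Dx_-.
\]
The last two terms are $O(\eps w)$. Since $k(w+\tilde w)\le2k^{1/4}w$, the bounds \eqref{theta} give $D\vartheta=L[\eta]+O(\eps w)$ and $|L[\eta]|\lesssim\sqrt\eps\,w$. By \eqref{mass}, we may thus replace $D\vartheta\,d\tilde\mu$ by $L[\eta](d\tilde x^0_++d\tilde x^0_-)$ with an error $O(\eps w)$.

The term with $d\tilde x^0_+$ is $D\mathcal T\eta$. The measure $d\tilde x^0_-$ gives mass $O(\lambda^{1/2})$ to $\{|\tilde t|\le\lambda^{-1/2}\}$. Outside that set $k\le\lambda^{1/2}$, and so $|L[\eta]|\lesssim\lambda^{1/8}w$. The term with $d\tilde x^0_-$ is therefore $O(\eps w)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemS}]
The function $\varphi=\psi/t$ is even and holomorphic on $\U$, vanishes to second order at $\infty$, and satisfies $\|\varphi\|_{L^1(\R)}\lesssim\|\psi\|$. On the annulus $\U$ we split $\varphi=\varphi_++\varphi_-$, where $\varphi_\pm$ is holomorphic on $\U\cup\{\pm\im t>0\}$ and vanishes at $\infty$. Explicitly,
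\[
\varphi_\pm(t)=\pm\frac1{2\pi i}\int_\R\frac{\varphi(\tilde t)}{\tilde t-t}\,d\tilde t\qquad(\pm\im t>0).
\]
Then $\varphi_+(-t)=\varphi_-(t)$, so $\mathcal K\psi=i\lambda(\varphi_--\varphi_+)$ is odd.

In the upper part of $\U_a\setminus\U_{a/2}$ we write $\mathcal K\psi=i\lambda(\varphi-2\varphi_+)$ and use $|t-\tilde t|\gtrsim|t|$. This gives
\begin{equation}\label{K}
|\mathcal K\psi|+|D\mathcal K\psi|\lesssim\|\psi\|\,|Dx^0_+|,
\end{equation}
since $|Dx^0_+|\simeq\lambda/|t|$ there. The same holds in the lower part by oddness. Dividing by $Dx^0_+$ and applying the maximum principle, we obtain \eqref{K} on all of $\U$.

We claim that $\mathcal T(\psi+\mathcal K\psi)=\psi$. Indeed, $t(\psi+\mathcal K\psi)=V_++V_-$, where $V_\pm=t(t\mp i\lambda)\varphi_\pm$. For real $t$, the quotient $(V_\pm(t)-V_\pm(\tilde t))/(t-\tilde t)$ is a bounded holomorphic function of $\tilde t$ in the half-plane $\pm\im\tilde t>0$. Moreover $\pi^{-1}d\tilde x^0_+$ is the Poisson measure of the point $\pm i\lambda$, where $V_\pm$ vanishes. Therefore
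\[
\mathcal T(\psi+\mathcal K\psi)=\frac{V_+(t)}{t-i\lambda}+\frac{V_-(t)}{t+i\lambda}=t\varphi=\psi
\]
on $\R$, and hence on $\U$.

Let $\zeta(t)=(\mathcal K\psi)(1/t)$, and define $\mathcal S\psi=\psi+\mathcal K\psi-\zeta$. By \eqref{K}, this belongs to $\X$ and has norm $O(\|\psi\|)$. Also $|\zeta|+|D\zeta|\lesssim\lambda|t|\,\|\psi\|$. For $t\in\Co$, \eqref{L} then gives $|L[\zeta]|\lesssim\lambda\|\psi\|$ uniformly in $\tilde t$. Thus $D\mathcal T\mathcal S\psi-D\psi=-D\mathcal T\zeta=O(\lambda\|\psi\|)$ on $\Co$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We return to the notation of the introduction. Put $J(s)=\la s\ra^{-d-1}$ and $\Psi(s)=\int_0^sJ$. With $x'=x-\alpha$ held fixed, the integrand of \eqref{muskat} equals $\dv_x\big(\alpha|\alpha|^{-d}\Psi(\Delta_\alpha f)\big)$. Hence, for every $r>0$,
\begin{equation}\label{divform}
\begin{aligned}
\M(f)={}&\dv\int_{|\alpha|<r}\frac\alpha{|\alpha|^d}\Psi(\Delta_\alpha f)\,d\alpha+\int_{\mathbb S^{d-1}}\Psi(\Delta_{re}f)\,de\\
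&+\nabla f\cdot B_r(f)-\int_{|\alpha|>r}\Delta_\alpha f\,J(\Delta_\alpha f)\frac{d\alpha}{|\alpha|^d},
\end{aligned}
\end{equation}
where $B_r(f)=\int_{|\alpha|>r}(J(\Delta_\alpha f)-1)\,\alpha|\alpha|^{-d-1}d\alpha$. For any $f\in W^{1,\infty}$ the right side is a distribution, and the same identity on annuli shows that it does not depend on $r$. We take it as the definition of $\M(f)$.

Let $\omega=\la x\ra^{-d-1}$ and $\|u\|_\omega^2=\int u^2\omega\,dx$. The first of our two lemmas compares a Lipschitz solution of any slope with a smooth approximate solution.

\begin{lemma}\label{stab}
Let $0<r\le1$, and let $f$ be a Lipschitz solution on $[0,T]$. Let $\bar f$ be continuous and satisfy $\partial_t\bar f=\M(\bar f)+R$. Suppose that $f$ and $\bar f$ are bounded by $L$ in $L^\infty(0,T;W^{1,\infty})$, and that $|\nabla^2\bar f|\le L/r$. Then, with $C=C(L,d)$,
\[
\|(f-\bar f)(t)\|_\omega\le e^{Ct/r}\Big(\|(f-\bar f)(0)\|_\omega+\int_0^t\|R(t')\|_\omega\,dt'\Big).
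\]
\end{lemma}

In the second, functions on $\R$ are regarded as functions of $x_1$.

\begin{lemma}\label{step}
There is a constant $L_0$ with the following property. Let $u\in C_c^\infty(\R)$, let $I$ be an open interval disjoint from its support, and let $n\ge1$ and $\kappa>0$. Then there are $\delta>0$ and $\phi\in C_c^\infty(I)$, with $|\phi'|\le L_0$ and $\|\phi\|_\omega\le\kappa$, such that no Lipschitz solution on $[0,1/n]$ satisfies both
\[
\sup_t\|f(t)\|_{W^{1,\infty}}\le n\qquad\text{and}\qquad\|f(0)-u-\phi\|_\omega\le\delta.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $n=1,2,\dots$, let $\phi_n$ and $\delta_n$ be given by Lemma \ref{step} with
\[
u=\sum_{j<n}\phi_j,\qquad I=(2^{-n},2^{1-n}),\qquad \kappa=2^{-n}\min\{1,\delta_1,\dots,\delta_{n-1}\}.
\]
The supports are disjoint, so $f_0=\sum_n\phi_n$ is $L_0$-Lipschitz and smooth for $x_1\ne0$. Moreover $\|f_0-\sum_{j\le n}\phi_j\|_\omega\le\delta_n$ for every $n$. A Lipschitz solution on $[0,T]$ with datum $f_0$ would contradict the choice of $\phi_n$ for all large $n$.
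\end{proof}

\subsection{Stability estimates}

\begin{proof}[Proof of Lemma \ref{stab}]
Let $u=f-\bar f$. By \eqref{divform}, $\partial_tu+R$ is the sum of a bounded function and the divergence of a bounded field. So we may test the equation with $\omega u$, and it suffices to prove
\begin{equation}\label{onesided}
\int\omega u\,(\M(f)-\M(\bar f))\,dx\le Cr^{-1}\|u\|_\omega^2.
\end{equation}

We have $|B_r(f)|+|\nabla B_r(f)|\lesssim1/r$ and $|\nabla\omega|\lesssim\omega$. Hence the term $\nabla u\cdot B_r(f)$ satisfies \eqref{onesided} after an integration by parts. The other differences coming from the last three terms of \eqref{divform} are bounded pointwise by a multiple of
\[
r^{-1}\int_{\mathbb S^{d-1}}|\delta_{re}u|\,de+\int K(\alpha)|\delta_\alpha u|\,d\alpha,\qquad K(\alpha)=\mathbf 1_{|\alpha|>r}|\alpha|^{-d-1}.
\]
This function has weighted norm $O(r^{-1}\|u\|_\omega)$ by the Cauchy--Schwarz inequality, because $\int K\lesssim1/r$ and $K*\omega\lesssim\omega/r$.

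For the first term of \eqref{divform}, put $p=\Delta_\alpha\bar f$, $s=\Delta_\alpha u$ and
\[
\Phi(p,s)=\int_0^s\big(\Psi(p+s')-\Psi(p)\big)\,ds'.
\]
For bounded $p$ and $s$ we have $0\le\Phi\lesssim s^2$, $|\Phi_p|\lesssim s^2$, $|\Phi_s|\le|s|$, and
\[
s\Phi_s-\Phi=\int_0^ss'J(p+s')\,ds'\ge c_0s^2,\qquad c_0=c_0(L,d)>0.
\]
The contribution of this term to \eqref{onesided} is
\[
Z=-\iint_{|\alpha|<r}|\alpha|^{-d}\,\alpha\cdot\nabla(\omega u)(x)\,\Phi_s(p,s)\,dx\,dx',\qquad\alpha=x-x'.
\]
With $x'$ fixed, $|\alpha|^{-1}\alpha\cdot\nabla u=s+\alpha\cdot\nabla_xs$ and $|\alpha\cdot\nabla_xp|\lesssim|\alpha|/r$. Thus
\[
|\alpha|^{-1}\alpha\cdot\nabla u\;\Phi_s=s\Phi_s+\alpha\cdot\nabla_x\big(\Phi(p,s)\big)+O(s^2|\alpha|/r).
\]
We integrate the middle term by parts in $x$, using $\dv(|\alpha|^{1-d}\alpha)=|\alpha|^{1-d}$. The boundary term at $|\alpha|=r$ contributes a nonpositive amount to $Z$, since $\Phi\ge0$. As $|s||\alpha|=|u(x)-u(x')|$, we obtain
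\[
Z\le\iint_{|\alpha|<r}\omega(x)|\alpha|^{1-d}\Big(-c_0s^2+\frac Cr|s|\big(|u(x)|+|u(x')|\big)\Big)\,dx\,dx'.
\]
Young's inequality and $\int_{|\alpha|<r}|\alpha|^{1-d}d\alpha\lesssim r$ give $Z\le Cr^{-1}\|u\|_\omega^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
On functions of $x_1$, the operator $\M$ is a positive multiple of the operator for $d=1$, and we absorb this factor by rescaling time. For such functions $\|\cdot\|_\omega\lesssim\|\cdot\|_{L^2(\R)}$. We use two known results for $d=1$.
\begin{itemize}
\item By \cite{CG}, there is a solution $U\in C([0,T_0];H^3(\R))$ with $U(0)=u$, for some $T_0>0$.
\item By \cite[Theorem 1.1]{CCFGL}, for interfaces that are flat at infinity, there is a solution $F\in C([0,T_*);H^3(\R))$ with $T_*<\infty$ and $\sup_{t<T_*}\|F_x(t)\|_{L^\infty}=\infty$.
\end{itemize}
Put $L_0=\|F_x(0)\|_{L^\infty}+1$. Fix $T_n<T_*$ with $\|F_x(T_n)\|_{L^\infty}>n$, and fix $x_0\in I$. In this proof $J(s)=\la s\ra^{-2}$, and constants may depend on everything except the small parameter $r$. For $0\le t\le rT_n$, let
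\[
\bar f=U+W,\qquad W(t,x)=rF\Big(\frac tr,\frac{x-x_0+Vt}r\Big),\qquad V=\int_\R\big(J(\Delta_\alpha u(x_0))-1\big)\frac{d\alpha}\alpha.
\]
We claim that the error $R=\partial_t\bar f-\M(\bar f)$ satisfies
\begin{equation}\label{residual}
\int_0^{rT_n}\|R\|_{L^2(\R)}\,dt=o(r^{3/2})\qquad\text{as }r\to0.
\end{equation}

With $p=\delta_\alpha U/\alpha$ and $s=\delta_\alpha W/\alpha$,
\[
R=VW_x-\int(U_x-p)\big(J(p+s)-J(p)\big)\frac{d\alpha}\alpha-\int(W_x-s)\big(J(p+s)-J(s)\big)\frac{d\alpha}\alpha.
\]
We have
\[
|U_x-p|\lesssim\min\{1,|\alpha|\},\qquad \|s\|_{L^2_x}\lesssim r^{1/2}\min\{1,r/|\alpha|\},\qquad \|W_x-s\|_{L^2_x}\lesssim r^{-1/2}|\alpha|.
\]
So the first integral is $O(r^{3/2}|\log r|)$ in $L^2$. In the second we use $J(p+s)-J(s)=O(|p|)$ for $|\alpha|<r$, and $J(p+s)-J(s)=J(p)-1+O(|p||s|)$ for $|\alpha|>r$. It then equals
\[
B_r(U)W_x+O\Big(\int_{|\alpha|<r}|p||W_x-s|\frac{d\alpha}{|\alpha|}+\int_{|\alpha|>r}|p||s|\frac{d\alpha}{|\alpha|}\Big).
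\]
Now pass to the variables $(t,x-x_0,\alpha)/r$, in which $W_x$ and $s$ do not depend on $r$. In these variables $p$ is bounded and tends to $u'(x_0)=0$ pointwise. Pairing $\alpha$ with $-\alpha$ shows that $B_r(U)$ is bounded and tends to $V$ pointwise. Minkowski's inequality and dominated convergence give \eqref{residual}.

Fix $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $x_0$, and put $\phi=\chi W(0)$ and $\delta=r^2$. For small $r$ we have $|\phi'|\le L_0$, $\|\phi\|_\omega\le\kappa$ and $rT_n\le1/n$. Moreover $\|\phi-W(0)\|_{L^2(\R)}=o(r^{3/2})$.

Suppose that, along a sequence $r\to0$, there are solutions $f_r$ satisfying both conditions in the lemma. Lemma \ref{stab} and \eqref{residual} give $\|(f_r-\bar f)(rT_n)\|_\omega=o(r^{3/2})$. If $d\ge2$, Fubini's theorem provides a line parallel to the $x_1$-axis on which the same bound holds in $L^2(x_0-1,x_0+1)$, and we restrict $f_r$ to that line. Then the functions
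\[
x'\mapsto r^{-1}(f_r-U)\big(rT_n,\,x_0+r(x'-VT_n)\big)
\]
converge to $F(T_n)$ in $L^2_{\rm loc}(\R)$. On each bounded interval their Lipschitz constants are at most $n+o(1)$, because $u'(x_0)=0$. Hence $\|F_x(T_n)\|_{L^\infty}\le n$, a contradiction. So every sufficiently small $r$ has the required property.
\end{proof}

\section{Appendix}

We use the notation of Section 2, with $E_0$ as in \eqref{E0}.

\begin{lemma}\label{kernel}
Let $m$ be large.
\begin{enumerate}
\item[(i)] The function $G$ in \eqref{green} is a fundamental solution of $\Delta+2\eps^2S^2$ on the cylinder.
\item[(ii)] We have $E=-\frac1{4\pi}\Lambda_0\log(x^2+y^2)+E_1$, where $E_1$ is even in $x$, holomorphic and $O(\eps^2)$ on
\[
\mathcal B=\{|\re x|<4,\ |\re y|<2,\ |\im x|<1,\ |\im y|<1\}.
\]
Hence, for $|x|,|y|\le1/2$, each of $E$, $\partial_yE$ and $\partial_xE$ has the form $A_1\log(x^2+y^2)+A_2$ with holomorphic $A_j=O(\eps^2)$. For $\partial_xE$ one has $A_j=O(\eps^2|x|)$.
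\item[(iii)] Let $0<\delta\le1$. Suppose that $(\re x,\re y)$ has distance at least $\delta$ from $2\pi\mathbb Z\times\{0\}$, that $|\im x|,|\im y|\le\delta/10$, and that $|\re y|\le3m$. Then $E$ is holomorphic near $(x,y)$, and
\[
|\partial_xE|\le C_\delta\,\eps^2\la y\ra e^{-|\re y|}|\sin x|.
\]
If also $\pm\re y\ge-1/\delta$, then $E^\pm=E\mp E_0(y)$ satisfies
\[
|E^\pm|+|\partial_yE^\pm|\le C_\delta\,\eps^2\la y\ra e^{-|\re y|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the expansion $\log(2\cosh\xi-2\cos\theta)=|\xi|-2\sum_{n\ge1}n^{-1}e^{-n|\xi|}\cos n\theta$. Multiply it by $\cosh\xi-\cos\theta$ and sum over the $m$ translates of $\theta$. Only the frequencies divisible by $m$ remain, and we find
\begin{equation}\label{series}
E=E_0(|y|)-\frac1{2\pi}\sum_{n\ge1}\frac{mn\sinh\eps|y|+\cosh\eps y}{n(m^2n^2-1)}\,e^{-n|y|}\cos nx.
\end{equation}

(i) We use $S\tilde S\sinh\eps(y-\tilde y)=T-\tilde T$ and $S\tilde S\cosh\eps(y-\tilde y)=1-T\tilde T$. They give $G=\frac1{2\pi}\sum_nG_n(y,\tilde y)e^{in(x-\tilde x)}$, where each $G_n$ is symmetric and, for $y\ge\tilde y$ and $n\geq1$,
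\begin{equation}\label{modes}
G_0=\frac m2\big(T(1-\eps\tilde y\tilde T)-\tilde T(1-\eps yT)\big),\qquad
G_{\pm n}=-\frac{(mn+T)(mn-\tilde T)}{2n(m^2n^2-1)}\,e^{-n(y-\tilde y)}.
\end{equation}
The functions $(mn\pm T)e^{\mp ny}$ solve $u''+(2\eps^2S^2-n^2)u=0$, and so do $T$ and $1-\eps yT$ when $n=0$. Evaluating their Wronskians at $y=0$ shows that $\partial_yG_n$ jumps by $1$ at $y=\tilde y$. This proves (i).

(ii) We have $\Lambda_j=2\sin\frac\eps2(x+2\pi j+iy)\,\sin\frac\eps2(x+2\pi j-iy)$. For $1\le|j|\le m/2$, both factors have size comparable to $\eps|j|$ on $\mathcal B$. The derivatives of order $l$ of $\log\Lambda_j$ are thus $O(|j|^{-l})$ for $1\le l\le4$. Those of $\Lambda_j$ are $O(\eps^2|j|^{2-l})$ for $l\le3$, and $O(\eps^4)$ for $l=4$. Since $\eps^4\la\log(\eps|j|)\ra\lesssim\eps^2j^{-2}$, the fourth derivatives of $\Lambda_j(1-\log2\Lambda_j)$ are $O(\eps^2j^{-2})$.

For $j=0$, the quotient $2\Lambda_0/(\eps^2(x^2+y^2))$ is a holomorphic function of $(\eps x,\eps y)$ that is close to $1$. So this term contributes $O(\eps^4\log m)$ to the fourth derivatives of $E_1$.

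Thus $E_1$ is holomorphic on the convex set $\mathcal B$, and it differs there from a cubic polynomial by $O(\eps^2)$. By \eqref{series}, $E_1=O(\eps^2)$ at the real points of $\mathcal B$. The coefficients of the polynomial are therefore $O(\eps^2)$, which proves the bound on $E_1$. The remaining statements follow from Cauchy's inequality and evenness in $x$.

(iii) For $\pm\re y\ge1$, replace $|y|$ by $\pm y$ in \eqref{series}. The coefficients and their $y$-derivatives are $O(\eps^2\la y\ra n^{-2})$, and $|\sin nx|\le ne^{n|\im x|}|\sin x|$. Summation gives the bounds.

For $|\re y|\le1$ we may assume $|\re x|\le\pi$. Then $\re(x^2+y^2)\ge\delta^2/2$, and (ii) applies. The factor $|\sin x|$ appears because $E$ is even about $x=0$ and about $x=\pm\pi$. Finally, $E^+-E^-=-2E_0$ and its derivative are $O(\eps^2)$ for bounded $y$, which covers the remaining range.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduction}]
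By symmetry, $\int T\,d\mu=0$. So the unbounded term of $G_0$ in \eqref{modes} does not contribute to $Q$ for large $|y|$, and $Q$ is bounded. Define
\[
P=\eps S(H)^2|X|\,Q,\qquad \rho=\sgn(Y(x)-y),\qquad v=-\nabla P-\rho e_z.
\]
Since $\partial_z y=m/|X|$, Lemma \ref{kernel}(i) gives, away from the vertical axis,
\[
\Delta P=\frac{mS(H)^2}{|X|S^2}\,(\Delta_{x,y}+2\eps^2S^2)Q=\frac{2m}{|X|}\,\delta(y-Y(x))=-\partial_z\rho.
\]
Near any nonzero point of the axis, $P$ is bounded and harmonic off the axis, so it extends harmonically. Away from the origin, $P$ is continuous and is $C^1$ up to the interface from each side. Being homogeneous of degree one, it is therefore Lipschitz, and $v$ is bounded.

Since $\dv v=0$ away from the origin, the normal component of $v$ is continuous across the interface. The mean of the two values of $\rho$ is zero, so this component is minus the mean normal derivative of $P$. It vanishes by hypothesis, because the coordinates $(x,y)$ are conformal on the sphere. Hence $\dv(\rho v)=0$ away from the origin. A point is removable for bounded divergence-free fields in $\R^3$, so (ii) follows.

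It remains to check that $v$ contains no additional background flow. Write $X'=(x',f(x'))$ for $x'\in\R^2$, and let
\[
V(X)=\frac1{2\pi}\lim_{R\to\infty}\int_{|x'|<R}\frac{X-X'}{|X-X'|^3}\,dx'.
\]
Consider the group generated by the rotation through $2\pi/m$ about the vertical axis and the half-turn about the horizontal line $\theta=\pi/2m$. It preserves the interface, the measure $dx'$ on it, the function $|x'|$ and the pressure $P$. It fixes no nonzero vector. So $X'/|X'|^3$ has mean zero on each circle $|x'|=r$. The rest of the integrand is $O(|x'|^{-3})$ at infinity, and the limit exists.

The field $V$ is homogeneous of degree zero and curl-free, and $\dv V=-\partial_z\rho$. Thus $V-\nabla P$ is harmonic on $\R^3$ and homogeneous of degree zero. It is therefore constant, and it vanishes by symmetry.

Finally, moving the center of the disc $|x'|<R$ by a fixed amount changes the integral by $O(1/R)$. So the jump relations for the single layer potential give, at each nonzero point of the interface,
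\[
\M(f)=2\pi\,\overline{\nabla P}\cdot(\nabla f,-1)=0,
\]
where $\overline{\nabla P}$ is the mean of the two one-sided limits. This is (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{APW} S. Agrawal, N. Patel and S. Wu, \emph{Rigidity of acute angled corners for one phase Muskat interfaces}, Adv. Math. 412 (2023).

\bibitem{AN} T. Alazard and Q.-H. Nguyen, \emph{Endpoint Sobolev theory for the Muskat equation}, Comm. Math. Phys. 397 (2023).

\bibitem{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem{BV} B. V. Bazaliy and N. Vasylyeva, \emph{The two-phase Hele-Shaw problem with a nonregular initial interface and without surface tension}, Zh. Mat. Fiz. Anal. Geom. 10 (2014).

\bibitem{Ca2} S. Cameron, \emph{Global well-posedness for the two-dimensional Muskat problem with slope less than 1}, Anal. PDE 12 (2019).

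\bibitem{Ca3} S. Cameron, \emph{Global wellposedness for the 3D Muskat problem with medium size slope}, arXiv:2002.00508.

\bibitem{CCFGL} \'A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez, \emph{Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. 175 (2012).

\bibitem{CNX} K. Chen, Q.-H. Nguyen and Y. Xu, \emph{The Muskat problem with $C^1$ data}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{CCGS} P. Constantin, D. C\'ordoba, F. Gancedo and R. M. Strain, \emph{On the global existence for the Muskat problem}, J. Eur. Math. Soc. 15 (2013).

\bibitem{CGSV} P. Constantin, F. Gancedo, R. Shvydkoy and V. Vicol, \emph{Global regularity for 2D Muskat equations with finite slope}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{CG} D. C\'ordoba and F. Gancedo, \emph{Contour dynamics of incompressible 3-D fluids in a porous medium with different densities}, Comm. Math. Phys. 273 (2007).

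\bibitem{CL} D. C\'ordoba and O. Lazar, \emph{Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{DLL} F. Deng, Z. Lei and F. Lin, \emph{On the two-dimensional Muskat problem with monotone large initial data}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{GL} F. Gancedo and O. Lazar, \emph{Global well-posedness for the three dimensional Muskat problem in the critical Sobolev space}, Arch. Ration. Mech. Anal. 246 (2022).

\bibitem{GGHP} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, S. V. Haziot and B. Pausader, \emph{Desingularization of small moving corners for the Muskat equation}, Ann. PDE 10 (2024).

\bibitem{GGNP} E. Garc\'ia-Ju\'arez, J. G\'omez-Serrano, H. Q. Nguyen and B. Pausader, \emph{Self-similar solutions for the Muskat equation}, Adv. Math. 399 (2022).

\bibitem{HKM} C. Hines, J. Kolesar and P. McGrath, \emph{New homogeneous solutions for the one-phase free boundary problem}, arXiv:2509.09409.

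\bibitem{KLV} J. R. King, A. A. Lacey and J. L. V\'azquez, \emph{Persistence of corners in free boundaries in Hele-Shaw flow}, European J. Appl. Math. 6 (1995).

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg, \emph{Global well-posedness for the critical 2D dissipative quasi-geostrophic equation}, Invent. Math. 167 (2007).

\bibitem{Ma} B.-V. Matioc, \emph{The Muskat problem in two dimensions: equivalence of formulations, well-posedness, and regularity results}, Anal. PDE 12 (2019).

\bibitem{Na} J. Na, \emph{Global self-similar solutions for the 3D Muskat equation}, arXiv:2411.01682.

\bibitem{NP} H. Q. Nguyen and B. Pausader, \emph{A paradifferential approach for well-posedness of the Muskat problem}, Arch. Ration. Mech. Anal. 237 (2020).

\bibitem{ST} P. G. Saffman and G. I. Taylor, \emph{The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid}, Proc. Roy. Soc. London Ser. A 245 (1958).

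\bibitem{XCCHN} Y. Xu, S. Cameron, K. Chen, R. Hu and Q.-H. Nguyen, \emph{The Muskat problem with a large slope}, arXiv:2411.01501.

\bibitem{Bes} \emph{Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$}, preprint, arXiv:2612.15014.

\end{thebibliography}

\end{document}
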